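\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Minimal conductivity of massless Dirac operators]
{Minimal conductivity and delocalization at all energies for massless Dirac operators in 2D random media}
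\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional massless Dirac operator with a bounded electric potential. We prove that its Kubo--Greenwood conductivity is at least $e^2/(\pi h)$, for every potential, every energy and every value of the broadening. The constant is optimal. For a stationary random potential of arbitrary strength, we deduce that wave packets spread at least diffusively in every energy interval, so that dynamical localization occurs nowhere. We also show that no bounded electric potential opens a spectral gap. The results hold for any odd number of Dirac cones coupled by a time-reversal invariant potential.
\end{abstract}

\maketitle

\section{Introduction}

The massless Dirac operator in the plane describes one valley of graphene, as well as the surface of a strong topological insulator \cite{FKM}. At the Dirac point the clean system has no density of states, and yet it conducts: one finds the value $e^2/(\pi h)$ per cone, known as the minimal conductivity \cite{Fr,LFSG,Ka}. In 2007 several groups predicted that a random electric potential cannot localize this system, however strong it is. Ostrovsky, Gornyi, and Mirlin \cite{OGM} and Ryu, Mudry, Obuse, and Furusaki \cite{RMOF} identified a $\Z_2$ topological term in the effective field theory. Nomura, Koshino, and Ryu \cite{NKR} gave a spectral flow argument. The simulations of \cite{BTBB,NKR} indicated that disorder even raises the conductivity above its clean value. This behavior is the opposite of what is expected for a two-dimensional Schr\"odinger operator.

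On the mathematical side, delocalization in two dimensions has mostly been derived from the Hall conductance \cite{BES}. Germinet, Klein, and Schenker \cite{GKS} proved that each band of a random Landau Hamiltonian contains an energy near which the moments of order $p$ grow at least like $T^{p/4-6}$. Dombrowski, Germinet, and Raikov \cite{DGR} obtained the same conclusion for magnetic disorder, and Chern insulators are treated in \cite{BOV,PRR}. These arguments compare two insulating regions, and they produce one delocalized energy between them. Whole intervals of delocalization are known for certain topological boundary states, see e.g. \cite{PSB,BC}, and a recent preprint \cite{OA} obtains absolutely continuous spectrum for the weakly disordered Anderson model in dimension $d\ge3$. For random Dirac operators in the plane, localization has been proved near the edges of a spectral gap \cite{BCZ}. We are not aware of a proof of the above predictions for the massless operator. Schmidt and Umeda \cite{SU} pointed out that even the existence of spectral gaps was undecided, and excluded gaps for special classes of potentials.

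Here we prove that the Kubo--Greenwood conductivity is never smaller than $e^2/(\pi h)$. The bound is deterministic, and it holds at each energy and for each broadening $\eta>0$. For a stationary potential it is strict, except in the clean system at the Dirac point. As a consequence, the averaged moments of order $p\ge2$ grow at least like $T^{p/2}$ in every energy interval. Neither a Wegner estimate nor independence is needed.

The strategy comes from the delocalization argument of \cite{GKS,DGR}: one computes a Hall conductance at zero disorder, carries it along as the coupling constant grows, and converts it into transport. In our setting there is no gap to protect a Fermi projection, so we follow the Cayley transform $(H-E+i\eta)(H-E-i\eta)^{-1}$ instead. For the clean operator at the Dirac point this is, up to a constant matrix, the reflection in a projection with Hall conductance $\pm1$. Time reversal preserves the parity of this number, in the form of a mod $2$ index \cite{AS}; see \cite{SB} for the use of such indices in topological insulators. Odd parity then yields, for every potential, a projection with nonzero Hall conductance, and a curvature estimate turns this into the sharp bound. The connection $d+\frac12U^{-1}dU$ used in the last step, and the link between its holomorphic subbundles and the Dirichlet energy of $U$, are borrowed from the theory of harmonic maps of Uhlenbeck \cite{Uh} and Valli \cite{Va}.

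The model and the theorems are presented in Section~\ref{sectresult}. Section~\ref{sectlattice} is devoted to a sharp inequality for time-reversal symmetric unitary operators on a lattice. We apply it to the Dirac operator in Section~\ref{sectproof}. The resolvent estimates needed there are collected in the Appendix, Section~\ref{sectapp}.

\section{Main Results}\label{sectresult}

Let $s_1,s_2,s_3$ be the Pauli matrices, and let $\nu$ be an \emph{odd} positive integer, the number of cones. In $L^2(\R^2;\C^2\otimes\C^\nu)$ consider
$$
H=D+V,\qquad D:=-i(s_1\partial_1+s_2\partial_2),
$$
with domain $H^1$. The $s_j$ act on the factor $\C^2$. Time reversal is the antiunitary map $\Theta\psi:=is_2\overline\psi$. It satisfies $\Theta^2=-1$ and commutes with $D$. We call $V$ \emph{admissible} if it is a bounded measurable function with values in the Hermitian matrices, and commutes with $\Theta$. For $\nu=1$ the admissible potentials are exactly the bounded real scalar functions.

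We write $\|\cdot\|_p$ for the Schatten norms, $\chi_\Lambda$ for the characteristic function of a set $\Lambda$, and $\chi_b$ for that of the unit square centered at $b\in\Z^2$.

\begin{definition}
Let $E\in\R$, $\eta>0$, and $G:=(H-E-i\eta)^{-1}$. The conductivity averaged over a square $\Lambda$ is
\begin{equation}\label{defsigma}
\sigma_\Lambda(E,\eta):=\frac{\eta^2}{|\Lambda|}\sum_{j=1,2}\|[x_j,G]\chi_\Lambda\|_2^2 .
\end{equation}
\end{definition}

Since $[x_j,G]=-iGs_jG$, this is the Kubo--Greenwood formula for $\frac12(\sigma_{11}+\sigma_{22})$, in units of $e^2/h$, with Lorentzian broadening $\eta$. It is finite by Lemma~\ref{lemCT}. It is also $\eta^2$ times the second moment of $|G(x,y)|^2$, the quantity which tends to zero with $\eta$ in the localized regime of the Anderson model \cite{FS}. For $\nu=1$ and $V\equiv E$ we have
\begin{equation}\label{clean}
\sigma_\Lambda(E,\eta)=\frac{4\eta^2}{(2\pi)^2}\int_{\R^2}\frac{dk}{(|k|^2+\eta^2)^2}=\frac1\pi .
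\end{equation}

\begin{theorem}\label{thmdet}
Let $V$ be admissible, $E\in\R$ and $\eta>0$. For every square $\Lambda$ with sides of length $L\in\N$ parallel to the axes,
\begin{equation}\label{maindet}
\sigma_\Lambda(E,\eta)\ge\frac1\pi-\frac CL,
\end{equation}
where $C$ depends only on $\nu$, $E$, $\eta$ and an upper bound for $\|V\|_\infty$. Moreover, $\spec H=\R$.
\end{theorem}

By a \emph{stationary potential} we mean a jointly measurable random field $V_\omega(x)$, with admissible and uniformly bounded realizations, whose law is invariant under $\Z^2$-translations. The basic example is the Anderson potential
$$
V_\omega(x)=\lambda\sum_{\gamma\in\Z^2}\omega_\gamma u(x-\gamma),
$$
where $u$ is real, bounded and compactly supported, the $\omega_\gamma$ are bounded i.i.d. real variables, and $\lambda\in\R$ is arbitrary. We denote by $\sigma(E,\eta)$ the expectation of \eqref{defsigma} for the unit square centered at the origin. For real $\cX\in C_0^\infty(\R)$, $p\ge0$ and $T>0$ we use the moments of \cite{GKS,DGR},
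$$
M_p(\cX,T):=\frac1T\int_0^\infty\E\left\{\left\|\la x\ra^{p/2}\e^{-itH_\omega}\cX(H_\omega)\chi_0\right\|_2^2\right\}\e^{-t/T}\,dt .
$$

\begin{theorem}\label{thmran}
Let $V_\omega$ be a stationary potential.
\begin{enumerate}[(i)]
\item For all $E\in\R$ and $\eta>0$,
\begin{equation}\label{mainran}
\sigma(E,\eta)\ge\frac1\pi .
\end{equation}
If $\nu=1$, equality holds if and only if, almost surely, $V_\omega=E$ a.e.
\item For every real $\cX\in C_0^\infty(\R)$,
\begin{equation}\label{diffusion}
\liminf_{T\to\infty}\frac{M_2(\cX,T)}T\ge\frac2{\pi^2}\int_\R\cX(E)^2\,dE .
\end{equation}
If $\cX\not\equiv0$, then $\liminf_{T\to\infty}T^{-p/2}M_p(\cX,T)>0$ for all $p\ge2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Dynamical localization near $E$ in the sense of \cite{GKS,DGR} implies that $M_2(\cX,T)$ is bounded in $T$ whenever $\cX$ is supported close enough to $E$. By \eqref{diffusion}, the region of dynamical localization is empty.
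\end{remark}

\begin{remark}
Both hypotheses are needed. For $\nu=1$ the mass term $ms_3$ breaks time reversal and opens a gap. For $\nu=2$ the potential $ms_3\otimes s_2$ commutes with $\Theta$ and opens a gap. Coupling $\nu-1$ cones in pairs in this way and letting $m\to\infty$, we see from \eqref{clean} that $1/\pi$ is optimal for each odd $\nu$.
\end{remark}

\begin{remark}
The simulations of \cite{BTBB,NKR} suggest that for Anderson potentials the conductivity diverges logarithmically at large scales. We do not prove this, and we make no claim about the spectral type of $H_\omega$.
\end{remark}

\section{Hall conductance and the energy of a unitary operator}\label{sectlattice}

Let $\mathcal S\subset\R^2$ be a locally finite set invariant under $L\Z^2$, $L>0$, and let $\Lambda$ be a period cell. In $\ell^2(\mathcal S;\C^m)$ let $X_1,X_2$ be the coordinate operators, and put $Z:=X_1+iX_2$. The Floquet transform
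$$
\hat\psi(k,y):=\sum_{\gamma\in L\Z^2}\e^{-ik\cdot(y+\gamma)}\psi(y+\gamma),\qquad y\in\mathcal S\cap\Lambda,
$$
identifies this space with the $L^2$ sections of a flat Hermitian bundle $\cE$ of finite rank over the torus $\T:=\R^2/(2\pi L^{-1}\Z^2)$. Under this identification $X_j=i\partial_j$, where $\partial_j=\partial/\partial k_j$, and the domain of $Z$ is $H^1(\T;\cE)$.

An operator $A$ commuting with the $L\Z^2$-translations becomes a field of matrices $A(k)$. We say that $A$ is \emph{smooth} if this field is $C^\infty$, that is, if the matrix elements of $A$ decay faster than any power of the distance. The trace per unit area and the associated norms are
\begin{equation}\label{trace}
\mathcal T(A):=\frac1{L^2}\tr(\chi_\Lambda A\chi_\Lambda)=\frac1{(2\pi)^2}\int_\T\tr A(k)\,dk,\qquad \tn{A}_p:=\mathcal T(|A|^p)^{1/p}.
\end{equation}

Let $\Theta$ be an antiunitary map of $\C^m$ with $\Theta^2=-1$, acting site by site. A unitary $U$ is called \emph{symmetric} if $\Theta U\Theta^{-1}=U^*$. To a smooth unitary $U$ we associate
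$$
\delta_U:=U^*[Z,U],\qquad Z_U:=\tfrac12(Z+U^*ZU)=Z+\tfrac12\delta_U .
$$
Thus $Z_U$ is the position halfway through the motion generated by $U$. It is an elliptic operator of first order on $\cE$. Its eigenspaces are therefore finite dimensional and consist of smooth sections.

\begin{theorem}\label{thmlattice}
Let $U$ be a smooth symmetric unitary such that $\dim\ker Z_U$ is odd. Then $\delta=\delta_U$ satisfies
\begin{equation}\label{energy}
\tn{\delta}_2^2\ge\frac4\pi,\qquad
\tn{\delta^2}_1^2\le4\,\tn{\delta}_2^2\Big(\tn{\delta}_2^2-\frac4\pi\Big).
\end{equation}
\end{theorem}

We begin with the stability of the parity. This is the mod $2$ index of \cite{AS}, and we include the short argument.

\begin{lemma}\label{lemparity}
Let $U_\lambda$, $\lambda\in[0,1]$, be smooth symmetric unitaries depending continuously on $\lambda$ in $C^1(\T)$. Then the parity of $\dim\ker(Z_{U_\lambda}-a)$ is independent of $\lambda\in[0,1]$ and $a\in\C$.
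\end{lemma}

\begin{proof}
Set
$$
K:=(Z-a)U_\lambda+U_\lambda(Z-a)=2U_\lambda(Z_{U_\lambda}-a).
$$
This elliptic operator from $H^1$ to $L^2$ depends continuously in norm on $(\lambda,a)$. Its formal adjoint is $\Theta K\Theta^{-1}$. Since $\Theta^2=-1$, it follows that
\begin{equation}\label{skew}
\la\Theta\phi,K\psi\ra=-\la\Theta\psi,K\phi\ra,\qquad\phi,\psi\in H^1 .
\end{equation}
Our scalar products are antilinear in the first variable, so this form is bilinear.

Fix a member $K_0$ of the family, and put $\mathcal N:=\ker K_0$ and $\mathcal M:=\mathcal N^\perp\cap H^1$. Then $K_0$ is an isomorphism from $\mathcal M$ onto $(\Theta\mathcal N)^\perp$. Hence, for $K$ close to $K_0$ and $\phi\in\mathcal N$, there is a unique $S\phi\in\phi+\mathcal M$ such that $KS\phi\in\Theta\mathcal N$. Every element of $\ker K$ is of the form $S\phi$. Consider on $\mathcal N$ the form
$$
\beta(\phi',\phi):=\la\Theta S\phi',KS\phi\ra=\la\Theta\phi',KS\phi\ra .
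$$
By the second expression, $S$ maps the radical of $\beta$ bijectively onto $\ker K$. By the first one and \eqref{skew}, $\beta$ is antisymmetric, so its rank is even. Thus $\dim\ker K\equiv\dim\mathcal N$ modulo $2$. The lemma follows because $[0,1]\times\C$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlattice}]
By Lemma~\ref{lemparity}, every complex number is an eigenvalue of $Z_U$. The idea is that so many eigensections must span a subbundle of positive degree, which requires a definite amount of curvature.

Choose eigensections $\psi_1,\dots,\psi_r$ of $Z_U$, with eigenvalues $a_1,\dots,a_r$, such that
$$
w:=\psi_1\wedge\dots\wedge\psi_r
$$
is not identically zero, and such that $r$ is maximal with this property. We have $1\le r\le\operatorname{rank}\cE$.

We claim that $w$ vanishes somewhere. Suppose it does not. Pick $a\in\C$ with $a-a_j\notin L(\Z+i\Z)$ for all $j$, and $\psi\ne0$ with $Z_U\psi=a\psi$. By maximality $\psi\wedge w\equiv0$, so $\psi=\sum_jc_j\psi_j$ with smooth functions $c_j$ on $\T$. The eigenvalue equation gives
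$$
i(\partial_1+i\partial_2)c_j=(a-a_j)c_j .
$$
On functions, the operator on the left has the eigenbasis $\e^{-ik\cdot\gamma}$, $\gamma\in L\Z^2$, with eigenvalues $\gamma_1+i\gamma_2$. Hence all $c_j$ vanish, which is absurd. The claim is proved.

Next, let $\alpha_j:=U^*\partial_jU$ and $\nabla_j:=\partial_j+\frac12\alpha_j$. This is a unitary connection on $\cE$. With $\nabla_\pm:=\nabla_1\pm i\nabla_2$ we have $Z_U=i\nabla_+$, $\delta=i(\alpha_1+i\alpha_2)$ and $\delta^*=i(\alpha_1-i\alpha_2)$. The identity $\partial_1\alpha_2-\partial_2\alpha_1=-[\alpha_1,\alpha_2]$ yields $[\nabla_1,\nabla_2]=-\frac14[\alpha_1,\alpha_2]$, that is,
\begin{equation}\label{curv}
[\nabla_+,\nabla_-]=-\tfrac14[\delta^*,\delta].
\end{equation}

Equip $\bigwedge^r\cE$ with the induced connection. The locally defined section $v:=\e^{i(a_1+\dots+a_r)k_1}w$ satisfies $\nabla_+v=0$. On a Riemann surface, a Cauchy--Riemann operator such as $\nabla_+$ annihilates a smooth frame near each point \cite[Section~5]{AB}. In such a frame $v$ has holomorphic components. Therefore $w$ has finitely many zeros $q$, and near each of them
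\begin{equation}\label{zeros}
|w(k)|^2=|k-q|^{2m_q}h_q(k),
\end{equation}
with an integer $m_q\ge1$ and a smooth function $h_q>0$.

Away from the zeros, let $P(k)$ be the orthogonal projection onto the span of the $\psi_j(k)$. From $\nabla_+v=0$ we obtain
$$
(\partial_1-i\partial_2)|v|^2=\la v,\nabla_-v\ra,\qquad
\Delta|v|^2=|\nabla_-v|^2+\la v,[\nabla_+,\nabla_-]v\ra .
$$
The curvature acts on $\bigwedge^r\cE$ as a derivation, so by \eqref{curv} the last term equals $-\frac14|v|^2\tr(P[\delta^*,\delta])$. Since $\log|v|^2-\log|w|^2$ is linear in $k$, the Cauchy--Schwarz inequality gives
$$
\Delta\log|w|^2=\frac{\Delta|v|^2}{|v|^2}-\frac{|\la v,\nabla_-v\ra|^2}{|v|^4}\ge-\frac14\tr\big(P[\delta^*,\delta]\big).
$$
Integrate over $\T$ with small discs around the zeros removed, and let the radii tend to zero. By Green's formula and \eqref{zeros}, the integral of the left-hand side tends to $-4\pi\sum_qm_q$. Hence
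\begin{equation}\label{chern}
\int_\T\tr\big(P[\delta^*,\delta]\big)\,dk\ge16\pi\sum_qm_q\ge16\pi .
\end{equation}

Finally, put $\delta_0:=(1-P)\delta P$. In each fiber,
$$
\tr\big(P[\delta^*,\delta]\big)=\|\delta_0\|_2^2-\|P\delta(1-P)\|_2^2,\qquad
\|\delta\|_2^2=\|\delta_0\|_2^2+\|\delta-\delta_0\|_2^2 .
$$
Together with \eqref{chern} and \eqref{trace}, this shows that
$$
\tn{\delta}_2^2\ge\frac4\pi+\tn{\delta-\delta_0}_2^2 .
$$
As $\delta_0^2=0$, we have $\delta^2=\delta(\delta-\delta_0)+(\delta-\delta_0)\delta_0$, whence $\tn{\delta^2}_1\le2\tn{\delta}_2\tn{\delta-\delta_0}_2$. Both inequalities in \eqref{energy} follow.
\end{proof}

For a reflection, the hypothesis of Theorem~\ref{thmlattice} can be read off from a Hall conductance. Recall that the Hall conductance of a smooth projection $P$ is, up to a sign convention, the degree of the bundle $\Ran P$ over $\T$.

\begin{lemma}\label{lemhall}
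Assume that $\cE$ has rank two. Let $U=S(2P-1)$, where $S$ is a constant unitary matrix acting site by site, and $P$ is a smooth projection with fibers of rank one and Hall conductance $c\ne0$. Then $\dim\ker Z_U=|c|$.
\end{lemma}

\begin{proof}
Since $S$ commutes with $Z$, we have $Z_U=PZP+(1-P)Z(1-P)$. Up to a constant factor, the two terms are Cauchy--Riemann operators on line bundles of degrees $|c|$ and $-|c|$, in some order. By the Riemann--Roch theorem, a holomorphic line bundle of degree $d\neq0$ over a torus has exactly $\max(d,0)$ independent holomorphic sections.
\end{proof}

\section{Proof of Theorems \ref{thmdet} and \ref{thmran}}\label{sectproof}

\subsection{First part: periodic potentials}

For an admissible $V$, introduce the Cayley transform
$$
U:=(H-E+i\eta)G=1+2i\eta G .
$$
It is unitary, and $\Theta U\Theta^{-1}=U^*$. Since $U^*G=G^*$, we have
\begin{equation}\label{delta}
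\delta:=U^*[x_1+ix_2,U]=2\eta\,G^*(s_1+is_2)G,\qquad\|\delta\|\le4/\eta .
\end{equation}

In this subsection $V$ is $L\Z^2$-periodic with $L\in\N$, and $\Lambda:=[-\frac12,L-\frac12)^2$. We use the notation \eqref{trace} for periodic operators in $L^2$ as well. By the Floquet decomposition, the norms $\tn{\cdot}_p$ satisfy H\"older's inequality and are unchanged by taking adjoints. The operators $U^*[x_j,U]$ are self-adjoint, so cyclicity of the trace gives
\begin{equation}\label{deltasigma}
\tn{\delta}_2^2=\sum_{j=1,2}\tn{[x_j,U]}_2^2=4\sigma_\Lambda(E,\eta).
\end{equation}

\begin{lemma}\label{lemper}
For periodic admissible $V$, the number $\sigma_\Lambda=\sigma_\Lambda(E,\eta)$ satisfies
\begin{equation}\label{per}
\sigma_\Lambda\ge\frac1\pi,\qquad
\eta^4\,\tn{\delta^2}_2^4\le2^{14}\,\sigma_\Lambda\Big(\sigma_\Lambda-\frac1\pi\Big).
\end{equation}
\end{lemma}

\begin{proof}
Replacing $V$ by $V-E$, we may assume that $E=0$. For $\lambda\in[0,1]$ let $G_\lambda$ and $U_\lambda$ correspond to the potential $\lambda V$. In this proof, constants do not depend on $\lambda$ or on the mesh $\eps$ introduced next.

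\smallskip
\emph{Step 1. Discretization.} Let $\eps>0$ with $L/\eps\in\N$. Divide $\Lambda$ and its translates into squares of side $\eps$, and let $\Pi$ be the orthogonal projection onto the functions which are constant on each square. It is periodic and commutes with $\Theta$. We identify $\Ran\Pi$ with $\ell^2(\mathcal S;\C^{2\nu})$, where $\mathcal S$ is the set of centers of the squares. Then $X_j=\Pi x_j\Pi$. Operators in $\Ran\Pi$ are extended by zero, which does not change their norms $\tn{\cdot}_p$.

Poincar\'e's inequality gives $\|(1-\Pi)\psi\|\le\eps\|\nabla\psi\|=\eps\|D\psi\|$, so that
$$
\|(1-\Pi)U_\lambda\Pi\|+\|\Pi U_\lambda(1-\Pi)\|\le C\eps .
$$
Hence $W_\lambda:=\Pi U_\lambda\Pi$ satisfies
\begin{equation}\label{almost}
\|W_\lambda^*W_\lambda-\Pi\|+\|W_\lambda W_\lambda^*-\Pi\|\le C\eps^2 .
\end{equation}
For small $\eps$ we can thus define in $\Ran\Pi$ the unitary
$$
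\widetilde U_\lambda:=W_\lambda(W_\lambda^*W_\lambda)^{-1/2}=(W_\lambda W_\lambda^*)^{-1/2}W_\lambda .
$$
It is symmetric, because $\Theta W_\lambda\Theta^{-1}=W_\lambda^*$. The matrix elements of $W_\lambda$ are continuous in $\lambda$, and by Lemma~\ref{lemCT} they decay exponentially, uniformly in $\lambda$. So $W_\lambda$ and $\widetilde U_\lambda$ are smooth, and continuous in $\lambda$ in $C^1(\T)$.

\smallskip
\emph{Step 2. The Hall conductance at $\lambda=0$.} The operator $\widetilde U_0$ is a direct sum of $\nu$ copies of the one for $\nu=1$, which we now examine. It is $\eps\Z^2$-periodic. As $\ker Z_{\widetilde U_0}$ is defined without reference to a period, we may use the period $\eps$, for which $\cE$ has rank two.

The symbol of $U_0$ is $s_3\,(n(k)\cdot s)$, where $s=(s_1,s_2,s_3)$ and
$$
n(k):=\frac{(2\eta k_2,\,-2\eta k_1,\,|k|^2-\eta^2)}{|k|^2+\eta^2}.
$$
This is an inverse stereographic projection, and $|n(k)-e_3|\le2\eta/|k|$ with $e_3=(0,0,1)$. The symbol of $W_0$ is $s_3\,(n_\eps(k)\cdot s)$, where
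$$
n_\eps(k):=\sum_{g\in2\pi\eps^{-1}\Z^2}\rho(k+g)\,n(k+g),\qquad
\rho(k):=\prod_{j=1,2}\frac{\sin^2(\eps k_j/2)}{(\eps k_j/2)^2}.
$$
Note that $\sum_g\rho(k+g)=1$ and $0\le1-\rho(k)\le\eps^2|k|^2$. For $k$ in $\mathcal B:=[-\pi/\eps,\pi/\eps]^2$ and $g\neq0$ we have $|k+g|\ge\pi/\eps$. Therefore, uniformly on $\mathcal B$,
$$
n_\eps(k)-n(k)=\sum_{g\ne0}\rho(k+g)\big(n(k+g)-e_3\big)-\big(1-\rho(k)\big)\big(n(k)-e_3\big)=O(\eps).
$$

Take a smooth $\zeta:\R^2\to[0,1]$ with $\zeta(k)=1$ for $|k|\le1$ and $\zeta(k)=0$ for $|k|\ge2$. The map $n'(k):=e_3+\zeta(\eps k)(n(k)-e_3)$ is constant near $\partial\mathcal B$, so it is defined on the torus, and $n'-n=O(\eps)$ on $\mathcal B$. For small $\eps$, the map $n'/|n'|$ takes the value $-e_3$ only at $k=0$, where its differential is invertible. Its degree is thus $\pm1$. The segment from $n'$ to $n_\eps$ avoids the origin, so $n_\eps/|n_\eps|$ has the same degree. We conclude that
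$$
\widetilde U_0=s_3(2P-1),\qquad P:=\tfrac12\big(1+|n_\eps|^{-1}n_\eps\cdot s\big),
$$
where $P$ has Hall conductance $\pm1$.

Returning to general $\nu$, Lemma~\ref{lemhall} gives $\dim\ker Z_{\widetilde U_0}=\nu$, which is odd. By Lemma~\ref{lemparity}, the dimension is odd for $\widetilde U:=\widetilde U_1$ too. Hence \eqref{energy} holds for $\delta_{\widetilde U}$ whenever $\eps$ is small.

\smallskip
\emph{Step 3. The limit $\eps\to0$.} We show that $\tn{\delta_{\widetilde U}-\delta}_2\to0$. We use the following fact. Let $B_\eps$ be uniformly bounded periodic operators with $B_\eps\to B$ and $B_\eps^*\to B^*$ strongly, and let $\tn{A}_2<\infty$. Then $B_\eps A\to BA$ and $AB_\eps\to AB$ in $\tn{\cdot}_2$, because $A\chi_\Lambda$ and $A^*\chi_\Lambda$ are Hilbert--Schmidt. This applies to $\Pi\to1$, to $W:=W_1\to U$ and, by \eqref{almost}, to $\widetilde U\to U$.

We have
$$
[X_j,W]=\Pi[x_j,U]\Pi-2i\eta\,\Pi x_j(1-\Pi)G\Pi+2i\eta\,\Pi G(1-\Pi)x_j\Pi .
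$$
Here $\|\Pi x_j(1-\Pi)\|\le\eps$ and $\tn{\Pi}_4=(2\nu\eps^{-2})^{1/4}$. Moreover $\tn{G}_4\le C\tn{(D+i)^{-1}}_4<\infty$. By H\"older's inequality, the last two terms are $O(\eps^{1/2})$ in $\tn{\cdot}_2$. Thus $[X_j,W]\to[x_j,U]$ in this norm. For $Y:=W^*W$ it follows that
$$
[X_j,Y]=[X_j,W^*]W+W^*[X_j,W]\longrightarrow[x_j,U^*]U+U^*[x_j,U]=0 .
$$
Expanding $Y^{-1/2}$ in powers of $\Pi-Y$ and using \eqref{almost}, we get $\tn{[X_j,Y^{-1/2}]}_2\le C\tn{[X_j,Y]}_2\to0$. Consequently
$$
[X_j,\widetilde U]=[X_j,W]Y^{-1/2}+W[X_j,Y^{-1/2}]\longrightarrow[x_j,U],
$$
and $\delta_{\widetilde U}\to\delta$ in $\tn{\cdot}_2$. Then also $\delta_{\widetilde U}^2\to\delta^2$ in $\tn{\cdot}_1$, so $\delta$ satisfies \eqref{energy}. Now \eqref{per} follows from \eqref{deltasigma} and from $\tn{\delta^2}_2^2\le16\eta^{-2}\tn{\delta^2}_1$, which is a consequence of \eqref{delta}.
\end{proof}

\subsection{Second part: minimal conductivity}

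\begin{proof}[Proof of Theorem \ref{thmdet}]
After translating $V$, we may take $\Lambda=[-\frac12,L-\frac12)^2$. Let $V'$ be the periodic extension of $V|_\Lambda$, and mark with a prime the objects associated with it. Let $A$ be one of the operators $Gs_1G$, $Gs_2G$, $\delta^2$. By Lemma~\ref{lemCT},
\begin{equation}\label{compare}
\Big|\|A\chi_\Lambda\|_2^2-\|A'\chi_\Lambda\|_2^2\Big|\le C\sum_{b\in\Lambda\cap\Z^2}\e^{-c\dist(b,\partial\Lambda)}\le CL .
\end{equation}
In particular $|\sigma_\Lambda-\sigma'_\Lambda|\le C/L$, and \eqref{maindet} follows from Lemma~\ref{lemper}.

Suppose that some real $E$ is not in $\spec H$. Then Lemma~\ref{lemCT}(ii) holds uniformly in $\eta\in(0,1]$, so $\sigma_\Lambda(E,\eta)\le C\eta^2$ with $C$ independent of $\eta$ and $L$. Taking first $\eta$ small and then $L$ large, we contradict \eqref{maindet}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmran}(i)]
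Keep the same $\Lambda$. By stationarity, $\E\sigma_\Lambda(E,\eta)=\sigma(E,\eta)$ for all $L$, so \eqref{mainran} follows from \eqref{maindet}.

We turn to the case of equality. By Lemma~\ref{lemCT}(ii), $\sigma'_\Lambda$ is bounded uniformly in $L$ and $\omega$. The second inequality in \eqref{per} and Jensen's inequality then give
$$
\Big(L^{-2}\,\E\|(\delta')^2\chi_\Lambda\|_2^2\Big)^2\le C\Big(\E\sigma'_\Lambda-\frac1\pi\Big).
$$
Letting $L\to\infty$ and using \eqref{compare}, we obtain
$$
\Big(\E\|\delta^2\chi_0\|_2^2\Big)^2\le C\Big(\sigma(E,\eta)-\frac1\pi\Big).
$$

Assume that $\nu=1$ and $\sigma(E,\eta)=1/\pi$. By stationarity, $\delta^2=0$ almost surely. Since $G^*$ is injective and $G$ has dense range, \eqref{delta} implies
$$
(s_1+is_2)GG^*(s_1+is_2)=0 .
$$
This says that one off-diagonal block of the self-adjoint operator $GG^*=((H-E)^2+\eta^2)^{-1}$ vanishes. So this operator commutes with $s_3$, and $\|(H-E)s_3\psi\|=\|(H-E)\psi\|$ for all $\psi\in H^1$. As $s_3Ds_3=-D$, we get
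$$
\operatorname{Re}\la D\psi,(V-E)\psi\ra=0,\qquad\psi\in H^1 .
$$
Take $\psi=\e^{ix_1}\phi(x)\xi$, where $\phi\in C_0^\infty(\R^2)$ is real and $\xi$ is a unit vector with $s_1\xi=\xi$. The identity becomes $\int(V-E)\phi^2\,dx=0$. Hence $V=E$ a.e. The converse is \eqref{clean}.
\end{proof}

\subsection{Third part: delocalization}

\begin{proof}[Proof of Theorem \ref{thmran}(ii)]
All operators below are functions of $H_\omega$, their commutators with $x_j$, or products of these. They are covariant under $\Z^2$-translations, and $\|\cdot\|$ denotes the supremum over $\omega$ of the operator norm. For such an operator $B$, stationarity gives
$$
\E\|B\chi_0\|_2^2=\sum_{b\in\Z^2}\E\|\chi_bB\chi_0\|_2^2=\sum_{b\in\Z^2}\E\|\chi_0B\chi_{-b}\|_2^2=\E\|\chi_0B\|_2^2 .
$$
Therefore the seminorm $N(A):=\big(\sum_j\E\|[x_j,A]\chi_0\|_2^2\big)^{1/2}$ obeys
\begin{equation}\label{leibniz}
N(AB)\le N(A)\|B\|+\|A\|N(B).
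\end{equation}
By \eqref{mainran}, $\eta N(G)=\sigma(E,\eta)^{1/2}\ge\pi^{-1/2}$.

Fix $E$ and set $\varphi_E(y):=(\cX(y)-\cX(E))/(y-E)$. This function is smooth on the circle $\R\cup\{\infty\}$. Hence $\varphi_E(H)=\sum_{n\in\Z}c_n\mathcal C^n$, where $\mathcal C:=(H+i)(H-i)^{-1}$ and the $c_n$ decay rapidly. By \eqref{leibniz}, $N(\mathcal C^n)\le|n|N(\mathcal C)$, so that $N(\varphi_E(H))<\infty$. Now
$$
G\cX(H)=\cX(E)G+\varphi_E(H)(1+i\eta G),\qquad\|1+i\eta G\|\le1 .
$$
Using \eqref{leibniz} again, we find
$$
\eta N(G\cX(H))\ge\big(|\cX(E)|-\eta\|\cX'\|_\infty\big)\,\eta N(G)-\eta N(\varphi_E(H)).
$$
Thus $\liminf_{\eta\to0}\eta N(G\cX(H))\ge\pi^{-1/2}|\cX(E)|$ for each $E$, and Fatou's lemma yields
\begin{equation}\label{fatou}
\liminf_{\eta\to0}\ \eta^2\int_\R N(G\cX(H))^2\,dE\ge\frac1\pi\int_\R\cX(E)^2\,dE .
\end{equation}

Choose $\eta=1/(2T)$. Since $G=i\int_0^\infty\e^{it(E+i\eta)}\e^{-itH}dt$, Plancherel's theorem gives
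$$
\int_\R\E\|\la x\ra^{p/2}G\cX(H)\chi_0\|_2^2\,dE=2\pi T\,M_p(\cX,T).
$$
The number $M_0=\E\|\cX(H)\chi_0\|_2^2$ does not depend on $T$. It is finite by Lemma~\ref{lemCT}(ii), because $\cX(H)(H-i)^2$ is bounded. Writing $[x_j,A]\chi_0=x_jA\chi_0-A\chi_0x_j$ and recalling that $|x|\le1$ on the support of $\chi_0$, we obtain
$$
\Big(\eta^2\int_\R N(G\cX(H))^2\,dE\Big)^{1/2}\le\Big(\frac{\pi M_2(\cX,T)}{2T}\Big)^{1/2}+\Big(\frac{\pi M_0}{2T}\Big)^{1/2}.
$$
Combined with \eqref{fatou}, this proves \eqref{diffusion}. The assertion for $p\ge2$ follows from H\"older's inequality $M_2\le M_p^{2/p}M_0^{1-2/p}$.
\end{proof}

\section{Appendix: resolvent estimates}\label{sectapp}

\begin{lemma}\label{lemCT}
Let $V$ be admissible and $z\in\C$, with $\|V\|_\infty\le K$, $|z|\le K$ and $\dist(z,\spec H)\ge d>0$. Put $G=(H-z)^{-1}$. Let
$$
A=G_1B_1G_2\cdots B_{n-1}G_n,\qquad n\ge2,
$$
where $G_l\in\{G,G^*\}$ and the $B_l$ are constant matrices of norm at most $2$. There exist $C,c>0$, depending only on $\nu,K,d,n$, such that for all $a,b\in\Z^2$:
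\begin{enumerate}[(i)]
\item $\|\chi_aG\chi_b\|_4\le C\e^{-c|a-b|}$;
\item $\|A\chi_b\|_2\le C$;
\item if $V'$ satisfies the same assumptions and equals $V$ on the disc of radius $r$ centered at $b$, then the corresponding product $A'$ satisfies $\|(A-A')\chi_b\|_2\le C\e^{-cr}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Combes--Thomas argument. Let $f(x):=\frac d2\min(|x-b|,|a-b|)$. Then
$$
\e^f(H-z)\e^{-f}=H-z+i(s_1\partial_1f+s_2\partial_2f),
$$
and the last term has norm at most $d/2$. Hence $G_f:=\e^fG\e^{-f}$ satisfies $\|G_f\|\le2/d$, and therefore $\|(D+i)G_f\|\le C$. Recall from \cite[Theorem~4.1]{Si} that
$$
\|g(x)h(-i\nabla)\|_4\le(2\pi)^{-1/2}\|g\|_{L^4}\|h\|_{L^4}.
$$
It follows that $\|\chi_aG_f\|_4\le C$. Since $\chi_aG\chi_b=\chi_a\e^{-f}G_f\e^f\chi_b$, we get (i). Taking adjoints gives the same bound for $G^*$.

To prove (ii), insert $1=\sum_a\chi_a$ to the left of each resolvent. Estimate two of the factors in $\|\cdot\|_4$, and the others in the operator norm, which is smaller. With $a_n:=b$, this gives
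\begin{equation}\label{chain}
\|A\chi_b\|_2\le C\sum_{a_0,\dots,a_{n-1}\in\Z^2}\exp\Big(-c\sum_{l=1}^n|a_{l-1}-a_l|\Big)\le C' .
\end{equation}

By the resolvent identity, $A-A'$ is a sum of $n$ products of $n+1$ resolvents, each containing one factor $V'-V$. Expand them as in \eqref{chain}. Every chain that contributes visits a point at distance at least $r-1$ from $b$, so its total length is at least $r-1$. Half of the exponent then gives the decay in (iii), and the other half makes the sum converge.
\end{proof}

\end{document}
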